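\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\AAA}{{\mathcal A}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\SSS}{{\mathcal S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title{The optimal arithmetic condition for hedgehogs of positive area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f(z)=e^{2\pi i\alpha}z+O(z^2)$ be a holomorphic germ with $\alpha$ irrational. Biswas showed that for some very Liouville $\alpha$ a hedgehog of $f$ can have positive area. We determine exactly the rotation numbers for which this can happen. They form the complement of an explicit class $\AAA$, defined by a double exponential analogue of Yoccoz's condition $\mathcal H$. For $\alpha\in\AAA$, the boundary of every Siegel compact of every germ has zero area, and so does every hedgehog. For each $\alpha\notin\AAA$ we construct a non-linearizable germ with a hedgehog of positive area. The class $\AAA$ contains all numbers with $\log q_{n+1}=O(q_n^d)$ for some $d$, in particular all Brjuno numbers.
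\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Consider a holomorphic germ $f(z)=e^{2\pi i\alpha}z+O(z^2)$ whose rotation number $\alpha$ is irrational, with convergents $p_n/q_n$. All germs with rotation number $\alpha$ are linearizable if and only if $\alpha$ is a Brjuno number, that is, $\sum q_n^{-1}\log q_{n+1}<\infty$ (\cite{brjuno}, \cite{yoccoz}). A {\it Siegel compact} of $f$ is a full continuum $K\supsetneq\{0\}$ such that $f$ is univalent near $K$ and $f(K)=K$. P\'erez-Marco proved that Siegel compacta always exist \cite{pmcircle}. When $f$ is not linearizable they are called {\it hedgehogs}.

\medskip

Building on constructions of P\'erez-Marco and Ch\'eritat (\cite{pmens}, \cite{cheritat}), Biswas \cite{biswas} found germs with hedgehogs of positive area, and asked whether polynomials or entire functions can have them. His rotation numbers cannot be prescribed: they are limits of rationals whose denominators are chosen sufficiently large at each stage. In the opposite direction, the postcritical set of a neutral quadratic polynomial has zero area. This was proved by Cheraghi for rotation numbers of high type (\cite{cheraghi1}, \cite{cheraghi2}) and by Lim in general \cite{lim}. Those proofs depend on a priori bounds for quadratic polynomials and do not apply to an arbitrary germ.

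\medskip

We show that for germs the question has an exact arithmetic answer. Let $\alpha_0=\{\alpha\}$ and $\alpha_{n+1}=\{1/\alpha_n\}$. For $0<x<1$ and $y\geq0$ put $\ell(x)=\log^+\log(1/x)$ and
$$
R_x(y)=\begin{cases}\exp(\exp y)&\text{if }y<\ell(x),\\ (y-\ell(x)+1)/x&\text{if }y\geq\ell(x).\end{cases}
$$
An {\it orbit} is a sequence $(Y_n)_{n\geq m}$, for some $m\geq 0$, with $Y_m\geq0$ and $Y_{n+1}=R_{\alpha_n}(Y_n)$. An index $n$ is {\it critical} for the orbit if $Y_n<\ell(\alpha_n)$. We say that $\alpha\in\AAA$ if every orbit has only finitely many critical indices. The same recursion with $e^y$ and $\log(1/x)$ in place of $\exp(\exp y)$ and $\ell(x)$ underlies Yoccoz's condition $\mathcal H$ for analytic circle diffeomorphisms \cite{yoccozcircle}.

\begin{theorem}\label{main}
There is a non-linearizable germ with rotation number $\alpha$ and a hedgehog of positive area if and only if $\alpha\notin\AAA$.
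\end{theorem}

The ``only if'' part is a case of the following statement, which also covers linearizable germs.

\begin{theorem}\label{zero}
Let $K$ be a Siegel compact of a germ with rotation number $\alpha\in\AAA$. Let $\Delta$ be the component of the interior of $K$ containing $0$, or the empty set if $0\in\partial K$. Then $K\setminus\Delta$ has zero area. In particular $\partial K$ has zero area, and $K$ has zero area if it is a hedgehog.
\end{theorem}

In terms of the denominators $q_n$ we obtain:

\begin{cor}\label{explicit}
If $\log q_{n+1}=O(q_n^d)$ for some $d$, then all hedgehogs with rotation number $\alpha$, and the boundaries of all Siegel compacta with rotation number $\alpha$, have zero area. If $\sum q_n^{-1}\log\log q_{n+1}=\infty$, then some hedgehog with rotation number $\alpha$ has positive area.
\end{cor}

The series here is the one in P\'erez-Marco's theorem on small cycles \cite{pmens}. It is not the threshold for area: numbers with $\log\log q_{n+1}\sim\sqrt{q_n}$ make it converge and are not in $\AAA$. For $\alpha\in\AAA$, Theorem \ref{zero} gives a negative answer to the question of \cite{biswas}, for all polynomials and entire functions at once. We do not treat these families for $\alpha\notin\AAA$. By Theorem \ref{main}, no purely local argument could exclude positive area there.

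\medskip

The double exponential arises as follows. The hedgehog is an intersection of almost invariant domains, each obtained from the previous one by cutting about $q_n$ slits. The map $f^{q_n}$ moves points in opposite directions on the two sides of a slit. If the slits have small area, this forces the maximum of $|f^{q_n}-\id|$ to decay doubly exponentially along them, and the arithmetic limits how far it can decay. The domains are bounded by a version of P\'erez-Marco's quasi-invariant curves (\cite{pmquasi}, \cite{pmbb}). The relation between area and growth is modelled on the estimate of Nazarov, Polterovich and Sodin for the positivity set of a harmonic function \cite{nps}. For the converse we combine Yoccoz's inverse renormalization \cite{yoccoz} with a quantitative form of the Runge approximation used in \cite{cheritat} and \cite{biswas}.

\medskip

Section 2 collects the arithmetic, and Theorem \ref{zero} is proved in Section 3. Section 4 sets up the construction, which is carried out in Section 5.

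\section{The arithmetic condition}

We write $E(z)=e^{2\pi iz}$, $T(z)=z+1$, $\bbD_r=\{|z|<r\}$, $\bbH_y=\{\Im z>y\}$ and $\bbH=\bbH_0$. The area of a set $W$ is $|W|$. The letters $C,c$ denote positive absolute constants which may change from line to line. The constants in $O(\cdot)$ and $\asymp$ are also absolute. We use freely the distortion theorems of Koebe and the estimates of Harnack and Beurling (see \cite{gm}).

Put $\ell_n=\ell(\alpha_n)$, $\beta_{-1}=1$ and $\beta_n=\alpha_0\cdots\alpha_n=|q_n\alpha-p_n|$. Then $\beta_{n-1}\asymp1/q_n$ and $\beta_{n+2}\leq\beta_n/2$. The numbers
$$
e_n=1+\alpha_n+\alpha_n\alpha_{n+1}+\cdots
$$
satisfy $1\leq e_n\leq4$ and $e_n=1+\alpha_ne_{n+1}$. The map $R_x$ is strictly increasing and $R_x(y)\geq y+1$, so every orbit tends to infinity.

\begin{lemma}\label{arith}
\begin{enumerate}
\item If $\alpha\in\AAA$, then $\inf_n\beta_{n-1}Y_n>0$ for every orbit with $Y_m>0$.
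\item If $\sum\beta_{n-1}\ell_n=\infty$, then $\alpha\notin\AAA$.
\item If an orbit has an infinite set $S$ of critical indices, then $\ell_n/\log q_n$ is unbounded on $S$. In particular $\beta_{n-1}\log(1/\alpha_n)$ is unbounded on $S$.
\end{enumerate}
\end{lemma}

\pf At a non-critical index, $\beta_nY_{n+1}=\beta_{n-1}Y_n-\beta_{n-1}(\ell_n-1)$. This gives (2). If $\alpha\in\AAA$ and $(Y_n')$ is the orbit with $Y'_m=0$, it also shows that $\beta_{n-1}(Y_n-Y_n')$ is eventually a positive constant. This gives (1).

For (3), put $u_n=\log(1/\beta_{n-1})$ and suppose that $\ell_n\leq du_n$ on $S$, with $d\geq1$. At a non-critical index,
$$
Y_{n+1}\geq \frac{Y_n}{\alpha_n\max(\ell_n,1)}\geq\alpha_n^{-1/2}Y_n.
$$
So if $m<n$ are large consecutive elements of $S$, then
$$
u_n\leq u_{m+1}+2\log Y_n\leq u_m+e^{du_m}+2\log(du_n).
$$
Hence $v_n=(d+2)u_n$ satisfies $v_n\leq\exp v_m$. On the other hand $Y_n\geq\exp(\exp Y_m)$. Iterating along $S$ contradicts the inequality $Y_n<\ell_n\leq v_n$. $\diamond$

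\medskip

The series in (2) converges if and only if $\sum q_n^{-1}\log\log q_{n+1}$ does. Thus Corollary \ref{explicit} follows from the two theorems and from (2) and (3). If $\log\log q_{n+1}\sim\sqrt{q_n}$, an orbit started from $0$ at a large index satisfies $Y_n\leq q_n^{1/3}<\ell_n$ by induction, so $\alpha\notin\AAA$.

\section{Hedgehogs of zero area}

Throughout this section $K$ is a Siegel compact of a germ $f$ with irrational rotation number $\alpha$. The hypothesis $\alpha\in\AAA$ is used only at the end.

\subsection{Approximation by almost invariant domains}

Given a Jordan domain $D_n\ni0$, let $\varphi_n:\bbD\to D_n$ be a Riemann map fixing $0$, and put $\Phi_n(z)=\varphi_n(E(\beta_{n-1}z))$ for $z\in\bbH$.

\begin{prop}\label{domains}
There is an absolute constant $C_0$ with the following property. For every $B>0$ there are decreasing Jordan domains $D_n$, defined for all large $n$ and with intersection $K$, such that:
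\begin{enumerate}
\item for $|j|\leq q_n$, the iterate $f^j$ maps $\Phi_n(\bbH_{C_0})$ univalently into $D_n$;
\item if $\beta_{n'-1}\leq\beta_{n-1}/16$, then $D_{n'}\setminus\{0\}\subset\Phi_n(\bbH_B)$.
\end{enumerate}
\end{prop}

\pf Let $\psi:\bbH/\bbZ\to\bbC\setminus K$ be conformal, with $\psi\to\infty$ as $\Im z\to+\infty$. By \cite[Theorem 2]{pmcircle}, $\psi^{-1}f\psi$ extends across $\bbR/\bbZ$ to an analytic circle diffeomorphism $g$ with rotation number $\pm\alpha$. Let $I_n(x)$ be the arc containing $x$ with endpoints $g^{q_{n-1}}(x)$ and $g^{q_n}(x)$, and let $m_n(x)$ be its length. Then $I_{n+1}(x)\subset I_n(x)$ and $\max m_n\to0$. The arcs $g^j(I_n(x))=I_n(g^jx)$, $0\leq j<q_n$, cover the circle with bounded multiplicity. We use two classical estimates (\cite[\S3]{yoccozcircle}, recalled in \cite{pmbb}), in which $S$ is the Schwarzian derivative:
$$
\|Dg^{q_n}-1\|_{C^0}\to0,\qquad |Sg^j(x)|\leq C_g\,\frac{\max m_n}{m_n(x)^2}\quad(0\leq j\leq q_n).
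$$
The first shows that $m_n'\to0$ uniformly. It also shows that, for large $n$, $m_{n'}\leq m_n/2$ under the hypothesis of (2). Indeed $I_n(x)$ then contains $16$ consecutive fundamental arcs of $g^{q_{n'-1}}$ starting at $x$, each of length at least $m_{n'}(x)/3$.

Fix a large number $A$. For $0\leq j\leq q_n$ put
$$
u_j(s)=\frac{g^j(x+sm_n(x))-g^j(x)}{m_n(g^jx)}.
$$
We claim that $u_j\to\id$ on the disk $|s|\leq3A$ as $n\to\infty$, uniformly in $x$ and $j$. This is a form of the Denjoy--Yoccoz lemma. The function $N=u_j''/u_j'$ solves $N'=N^2/2+Su_j$. On $\bbR$ we have $Su_j\to0$ locally uniformly and $N$ does not blow up, so $N\to0$ there. As $u_j$ maps an interval of length one containing $0$ onto an interval of length one, $u_j'(0)\to1$. Suppose $|u_i'|\leq2$ on the disk for all $i<j$. Then $u_j$ is defined on the disk, and the chain rule bounds $|Su_j|$ there by $C_g\sum_i m_n(g^ix)^2$, which tends to $0$. The differential equation gives $u_j'\to1$ on the disk, and the claim follows by induction on $j$.

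Let $D_n(s)=K\cup\psi(\{0<\Im z<sm_n(\Re z)\})$ and $D_n=D_n(A)$. By the claim, applied also to the inverses of the $u_j$, the map $f^j$ sends $D_n(A-1)$ into $D_n$ for $|j|\leq q_n$. Let $G=\Im\Phi_n^{-1}$, a multiple of the Green function of $D_n$. Let $M$ be its maximum on $\gamma=\partial D_n(A/2)$. In the coordinate $\psi$, rescaled by $m_n(x)$, the region between $\gamma$ and $\partial D_n$ converges to a straight strip of width $A/2$. Hence $G\leq\eta:=3M/A$ on $D_n\setminus D_n(A-1)$. So $f^j$ maps $\{G>\eta\}$ into $D_n$, and $G\circ f^j\geq G-\eta$ on this set by the maximum principle.

Apply this to a point of $\gamma$ where $G=M$. In the coordinate $\psi$, every point of $\gamma$ lies within $O(m_n)$ of one of its first $q_n$ iterates. By Harnack's inequality $G\geq cM$ on $\gamma$, and hence on $D_n(A/2)$. The annulus between $\gamma$ and $\partial D_n$ therefore contains $\{0<G<cM\}$ and lies in $\{0<G<M\}$, so its modulus is $\asymp M\beta_{n-1}$. Computed in the coordinate $\psi$, this modulus is $\asymp A/\int_0^1m_n^{-1}dx\asymp A/q_n$. Thus $M\asymp A$. It follows that $\eta\leq C$, which proves (1). It also follows that $G\geq cA$ on $D_n(A/2)$, which proves (2) when $A$ is large in terms of $B$. $\diamond$

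\medskip

We take $B$ to be a sufficiently large absolute constant. None of the constants below depends on it. Fix a large $n$, and write $x=\alpha_n$ and $L=1/\beta_{n-1}$. For $\tau=L(j\alpha-k)$ with $j,k\in\bbZ$ and $|j|\leq q_n$, let $F_\tau:\bbH_{C_0}\to\bbH$ be the lift of $f^j$ by $\Phi_n$ for which $F_\tau(z)-z\to\tau$ as $\Im z\to+\infty$. These maps commute. Put
$$
P=F_1,\qquad Q=F_x,\qquad V=Q-\id.
$$
Thus $P$ and $Q$ lift $f^{\pm q_{n-1}}$ and $f^{\mp q_n}$. Hats will denote the corresponding maps for $n+1$.

\begin{lemma}\label{lattice}
For $y=\Im z\geq C$ we have
\begin{gather}
\Im F_\tau(z)=y+O(1),\qquad F_\tau'(z)=1+O(1/y),\label{L1}\\
P(z)=z+1+O(1/y),\qquad V(z)=x+O(1/y),\label{L2}\\
V(F_\tau(z))=V(z)(1+O(1/y)).\label{L3}
\end{gather}
Every point of the horizontal line through $z$ is within distance $C$ of some $F_\tau(z)$.
\end{lemma}

\pf The maximum principle gives $\Im F_{\pm\tau}(z)\geq y-C_0$. This implies the first estimate in (\ref{L1}), and the second follows from the gradient bound for harmonic functions.

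Let $\Lambda(y)$ be the supremum of $|P-\id|+|V|$ on $\bbH_y$. It is continuous and tends to $1+x$ at infinity. Suppose that $y$ is large and $\Lambda(y)\leq10$. Let $d$ be $P-\id$ or $V$. Then
$$
d(F_\tau z)=F_\tau(z+d(z))-F_\tau(z)=d(z)(1+O(1/y)).
$$
Consecutive numbers $\tau$ with $0\leq j<q_n$ differ by $1$ or $1+x$, so the corresponding points $F_\tau(z)$ are at distance $O(1)$ from each other. This gives the last assertion. Since $d'=O(1/y)$, the function $d$ is constant up to $O(1/y)$ on the line through $z$. Its mean over a period is $1$ or $x$ respectively. So (\ref{L2}) holds and $\Lambda(y)\leq3$. By continuity, $\Lambda(y)\leq3$ for all $y\geq C$. $\diamond$

\medskip

Let $\chi:\bbH\to\bbH$ satisfy $\Phi_n\circ\chi=\Phi_{n+1}$. It is univalent, and $\chi(w+L/x)=\chi(w)+L$. The harmonic function $\Im\chi(w)-x\Im w$ is non-negative and has a limit $h\geq0$ at $+i\infty$. Together with Proposition \ref{domains}(2) this gives $\Im\chi(w)\geq\min(B,\Im w/16)$. Hence $F_\tau\circ\chi=\chi\circ\hat F_{\tau/x}$ on $\bbH_C$.

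\begin{lemma}\label{transition}
There is an absolute constant $C_1\geq1$ such that, for $\Im w\geq C$,
\begin{equation}\label{T1}
V(\chi(w))=\chi'(w)\bigl(1+O(1/\Im w)\bigr),\qquad|V'(\chi(w))|\leq C_1/\Im w.
\end{equation}
Moreover $\Im\chi(w)=x\Im w+h+O(1)$ if $x\Im w\geq C$, and $\Im\chi(w)\leq x\Im w+h+C$ on all of $\bbH$.
\end{lemma}

\pf We have $V\circ\chi=\chi\circ\hat P-\chi$. The first estimate in (\ref{T1}) follows from (\ref{L2}) and Koebe's theorem. Taking its logarithmic derivative, and using $\chi''/\chi'=O(1/\Im w)$, gives the second.

Write $1/x=a+\alpha_{n+1}$ with $a$ an integer, so that $\hat F_{1/x}=\hat P^a\circ\hat Q$. If $x\Im w\geq C$, this map displaces $w$ by approximately $1/x$, while $P$ displaces $\chi(w)$ by approximately $1$. So $|\chi'(w)|\leq2x$ by Koebe's theorem. The points $\hat F_{\tau/x}(w)$ with $0\leq j<q_n$ come within $O(1/x)$ of every point of the horizontal line through $w$, because consecutive ones differ by $\hat F_{1/x}$ or $\hat F_{1/x}\circ\hat P$. At these points $\Im\chi=\Im\chi(w)+O(1)$, by (\ref{L1}). So $\Im\chi$ is constant up to $O(1)$ on the line, where its mean is $x\Im w+h$. Finally, since $\chi$ is injective, it maps the points below the line $x\Im w=C$ to points below the image of that line. $\diamond$

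\subsection{The loss of area in one step}

The next lemma produces a definite amount of area outside the image of $\chi$ wherever $V$ grows at a steady rate.

\begin{lemma}\label{holes}
There are absolute constants $0<\varepsilon\leq1/100$ and $N_0\geq2$ with the following property. Let $N\geq N_0$, and let $V$ be holomorphic on $\bbD_4$ with $V(0)\neq0$. Suppose that $\log|V/V(0)|$ is at most $8N$ on $\bbD_4$ and at most $-N$ on $\bbD_4\cap\bbH_1$. Let $\chi:\bbH\to\bbC$ be univalent, with
$$
|V(\chi(w))/\chi'(w)-1|\leq\varepsilon,\qquad|V'(\chi(w))|\leq C_1/\Im w
$$
whenever $\chi(w)\in\bbD_4$. Then $|\bbD_3\setminus\chi(\bbH)|\geq c$.
\end{lemma}

\pf By Jensen's formula and the Borel--Carath\'eodory inequality, on $\bbD_{5/2}$ we have
$$
g:=V'/V=\sum_j\frac1{z-z_j}+k(z),
$$
with $O(N)$ terms in the sum and $|k|,|k'|\leq CN$. Hence $\|g\|_{L^{3/2}(\bbD_2)}\leq CN$. The function $\log|V/V(0)|$ has non-negative mean on $\bbD_2$ and is at most $-N$ on a fixed part of it. So $\|g\|_{L^1(\bbD_2)}\geq cN$ by Poincar\'e's inequality. By H\"older's inequality, $|g|\geq cN$ on a subset of $\bbD_2$ of area at least $c$.

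Remove from this set the disks $B(z_j,N^{-2/3})$, and then the points where $\sum|z-z_j|^{-2}>N^{3/2}$. By Chebyshev's inequality the area removed is $O(N^{-1/3})$. Put $\eta=1/(20C_1)$ and $R=6+4\log(1/\eta)$, and take $\varepsilon$ much smaller than $\eta$. Let $z_*$ be a remaining point and $\kappa=g(z_*)$. On the disk $W=B(z_*,R/|\kappa|)$ we have $g'=O(N^{3/2})$. So $|g/\kappa-1|\leq\varepsilon$ on $W$ if $N_0$ is large. By Vitali's covering lemma, it suffices to find in $W$ a disk of radius $\varepsilon/|\kappa|$ which misses $\chi(\bbH)$.

Put $p=\kappa V$. Since $p'/p$ is close to $\kappa$, there is such a disk in $B(z_*,5/|\kappa|)$ on which $\arg p=-\pi/2+O(\varepsilon)$. Suppose it contains a point $z=\chi(w)$. Put $\zeta(s)=\chi(w+is)$ and $s_0=1/|p(z)|$. As long as $\zeta(s)$ stays in $W$,
$$
\frac d{ds}\,\frac1{p(\zeta)}=-i\,\frac{g(\zeta)}\kappa\,\frac{\chi'}{V(\zeta)}=-i+O(\varepsilon).
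$$
So $1/p(\zeta(s))=i(s_0-s)+O(\varepsilon s_0)$ for $s\leq s_0$. For $s\leq s_1=(1-\eta)s_0$ this gives $|\kappa\zeta'(s)|\leq4/(s_0-s)$, so $\zeta$ does stay in $W$ up to time $s_1$. At that time $|V'(\zeta)|\geq|p(\zeta)|/2\geq1/(4\eta s_0)>C_1/s_1$, contrary to the hypothesis. $\diamond$

\medskip

Put
$$
a_n(y)=|D_n\setminus\Phi_n(\bbH_y)|,\qquad\lambda_n=|D_n\setminus D_{n+9}|,
$$
with $a_n(y)=0$ for $y\leq0$. For $y>0$ the derivative $a_n'(y)=\int_0^L|\Phi_n'(u+iy)|^2du$ is decreasing, by Parseval's formula. So $a_n$ is concave there.

\begin{prop}\label{onestep}
There is an absolute constant $C_2$ such that for each large $n$ there is an integer $M$, with $0\leq M\leq6\ell_n$, satisfying:
\begin{enumerate}
\item $a_{n+1}\bigl((y-C_2(M+1))/\alpha_n\bigr)\leq a_n(y)+C_2\lambda_n$ for all $y\geq C_2(M+1)$;
\item $a_{n+1}\bigl(\exp(\exp(M/8))\bigr)\leq a_n(C_2)+C_2\lambda_n$ if $M\geq C_2$.
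\end{enumerate}
\end{prop}

\pf Choose an absolute constant $b$ so large that the relative error in (\ref{T1}) is at most $\varepsilon$ on $\bbH_b$. Then choose an absolute constant $H$, much larger than $b$ and $N_0$. We assume $B\geq2b$ and $L\geq100H$. Put $U=\chi(\bbH_b)$ and $U^-=\chi(\bbH_{2b})$. By Proposition \ref{domains}(2), $\Phi_n(U^-)\supset D_{n+9}\setminus\{0\}$. So
\begin{equation}\label{loss}
|\Phi_n(\bbH\setminus U^-)|\leq\lambda_n.
\end{equation}

The function $\mu(y)=\log\max_{\Im z=y}|V|$ is convex and non-increasing for $y\geq H$, and $\log x\leq\mu\leq\log2$. So the numbers $\nu_i=\mu(iH)-\mu((i+1)H)$ are non-increasing. We consider only the integers $i$ with $20\leq i\leq h/H-5$. Call such an $i$ {\it exceptional} if $\nu_i>N_0$ and $\nu_{i-4}>2\nu_i$, and let $M$ be the number of exceptional $i$. If $M\geq1$, at least $M/4$ of them are spaced by $4$ or more, so $\nu_{16}\geq2^{M/4}N_0$. Therefore
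\begin{equation}\label{small}
|V|\leq\exp(-2^{M/4})\quad\text{on }\bbH_{17H}.
\end{equation}
Since $\mu\geq\log x$, we get $M\leq6\ell_n$.

We claim that if $i$ is not exceptional, then every disk of radius $5H$ centred on the line $\Im z=iH$ contains area at least $c$ outside $U^-$.

Suppose first that $\nu_i\leq N_0$. Let $z_0$ maximize $|V|$ on the line $\Im z=(i+2)H$. Then $|V/V(z_0)|\leq\exp(N_0/\sqrt H)$ on $B(z_0,\sqrt H)$. As $H$ is large, $V/V(z_0)$ is close to $1$ on $B(z_0,C)$. By (\ref{L3}) and the last assertion of Lemma \ref{lattice}, it is close to $1$ on the whole line. The mean of $V$ is $x$, so $|V/x-1|\leq1/10$ on $\bbH_{(i+2)H}$. Let $z=\chi(w)$ be a point of $U$ in this half-plane. By (\ref{T1}), $\Im\chi$ increases along the vertical ray from $w$ at a rate between $x/2$ and $2x$. Following the ray until $x\Im w\geq C$ and using Lemma \ref{transition}, we find $\Im z\geq h-C$. Hence $U$ misses the strip $(i+2)H<\Im z<(i+4)H$, and the claim holds.

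Suppose next that $\nu_i>N_0$ and $\nu_{i-4}\leq2\nu_i$. Let $z_0$ maximize $|V|$ on the line $\Im z=iH$. After rescaling by $H$, Lemma \ref{holes} applies to $B(z_0,4H)$ with $N=\nu_i$. So $W=B(z_0,3H)\setminus U$ has area at least $cH^2$. The sets $F_\tau(W)$ miss $U^-$, because $F_{-\tau}(U^-)\subset U$. The claim now follows from Lemma \ref{lattice}.

By Koebe's theorem, $|\Phi_n'|$ varies by a bounded factor on each of the disks in the claim. So (\ref{loss}) gives $\lambda_n\geq c\sum a_n'(iH)$, summed over the non-exceptional $i$. Since $a_n'$ is decreasing,
\begin{equation}\label{band}
a_n(h-5H)-a_n((M+20)H)\leq C\lambda_n.
\end{equation}
By Lemma \ref{transition}, the left side of (1) is at most $a_n(y+s)$, where $s=h+C-C_2(M+1)$. We may assume $s>0$. Put $y_0=(M+20)H$. If $C_2$ is large, then $y_0\leq y$ and $y_0+s\leq h-5H$. By concavity and (\ref{band}),
$$
a_n(y+s)-a_n(y)\leq a_n(y_0+s)-a_n(y_0)\leq C\lambda_n.
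$$
This proves (1).

For (2), put $Y=\exp(\exp(M/8))$, with $M$ large. By (\ref{small}), $|V|$ and $|V'|$ are at most $Y^{-2}$ on $\bbH_{18H}$. The map $\sigma(z)=z-3iYV(z)$ is therefore injective there, and $C^1$-close to the identity. Let
$$
W=\chi(\{2b<\Im w\leq Y\})\cap\bbH_{20H}.
$$
We show that $\sigma(W)$ misses $U$. Let $z\in W$ and $v=V(z)$, and suppose that $\sigma(z)=\chi(w')$ with $\Im w'>b$. On $B(z,10Y|v|)$ we have $V=v(1+O(1/Y))$. Integrating (\ref{T1}) from $w'$ to $w''=w'+3iY$ gives $|\chi(w'')-z|\leq Y|v|/10$ and $|\chi'(w'')|\geq|v|/2$. By Koebe's quarter theorem $z\in\chi(B(w'',Y))$. So $\Im\chi^{-1}(z)>2Y$, a contradiction.

By (\ref{loss}) it follows that $|\Phi_n(W)|\leq C|\Phi_n(\sigma(W))|\leq C\lambda_n$. The rest of $D_{n+1}\setminus\Phi_{n+1}(\bbH_Y)$ has area at most $\lambda_n+a_n(20H)$. This proves (2). $\diamond$

\medskip

\noindent{\bf Proof of Theorem \ref{zero}:} Let $(Y_n)_{n\geq m}$ be the orbit which starts at a large index $m$ from a large absolute constant $Y_m$. Put
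$$
y_n=16C_2Y_n+17C_2e_n.
$$
We claim that $a_{n+1}(y_{n+1})\leq a_n(y_n)+C_2\lambda_n$ for all $n\geq m$. By Proposition \ref{onestep}(1) and the identity $e_n=1+\alpha_ne_{n+1}$, this holds whenever
$$
16\alpha_nY_{n+1}+M\leq16Y_n+16.
$$
If $n$ is not critical, this inequality follows from $M\leq6\ell_n$. If $n$ is critical, then $\alpha_nY_{n+1}\leq1$, so it holds when $M\leq16Y_n$. In the remaining case $\exp(\exp(M/8))\geq\exp(\exp(2Y_n))\geq y_{n+1}$, and Proposition \ref{onestep}(2) gives the claim.

We may take $B\geq y_m$, so that $a_m(y_m)\leq|D_m\setminus K|$. Also $\sum_{n\geq m}\lambda_n\leq9|D_m\setminus K|$. Hence $a_n(y_n)\leq C|D_m\setminus K|$ for all $n\geq m$. By Lemma \ref{arith}(1), $\beta_{n-1}y_n$ is bounded below. So there is $r<1$, depending on $m$, such that
$$
|K\setminus\varphi_n(\bbD_r)|\leq C|D_m\setminus K|\qquad(n\geq m).
$$
By Carath\'eodory's kernel theorem, $\varphi_n(\bbD_r)$ lies in $\Delta$ for large $n$ if $\Delta\neq\emptyset$, and shrinks to $0$ otherwise. Thus $|K\setminus\Delta|\leq C|D_m\setminus K|$, which tends to $0$ as $m\to\infty$. Finally, if $\Delta\neq\emptyset$ then $f$ is an automorphism of $\Delta$, and so is linearizable. $\diamond$

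\section{Scheme of the construction}

A {\it model} for $x\in(0,1)$ is a pair $(X,\chi)$, where $X$ is holomorphic and $1$-periodic on $\bbH$ with $|X|\leq1$, and $\chi:\bbH\to\bbH$ is univalent with
$$
\chi'=X\circ\chi,\qquad\chi(w+1/x)=\chi(w)+1,\qquad\Im\chi(i)\leq2.
$$
Thus $\chi(\bbH)$ is a linearization domain of the vector field $X\,\partial/\partial z$. By the maximum principle $\Im\chi(w)\geq x\Im w$. The {\it trivial model} is $X=x$, $\chi(w)=xw$.

\subsection{Approximation by linearization domains}

We need models whose domain omits only thin slits, of half-width $\delta(y)$ at height $y\leq h$. The parameter $A$ below controls the height of $\chi^{-1}$ between the slits.

\begin{prop}\label{model}
There is an absolute constant $C_*\geq1$ with the following property. Let $h\geq2$, let $\delta:[0,h]\to(0,1/100]$ be $1$-Lipschitz, and suppose that
$$
\int_0^h\frac{dy}{\delta(y)}\leq2J,\qquad\exp(\exp(C_*J))\leq A\leq\frac1{10x}.
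$$
Then there is a model $(X,\chi)$ for $x$ such that $|X|\leq A^{-1/2}$, $\chi(i\bbR_+)\subset\{\Re z=1/2\}$, and $X$ has a zero of height at least $\frac1{2\pi}\log\frac1{2Ax}$. Moreover there is a function $v\geq0$ on $\bbH$ such that $m(y)=\max_{\Im z=y}v(z)$ is increasing, $\tau:=m(1/2)\geq A^{1/2}$, and:
\begin{enumerate}
\item $\chi(\bbH)\supset\{v>2\tau\}$, and $v-2\tau\leq\Im\chi^{-1}\leq v$ on $\chi(\bbH)$;
\item $m(h+1)\leq CA$, and $m(y)\geq e^{c(y-y')}m(y')$ for $1/2\leq y'\leq y\leq h$;
\item $v(z)\geq c\,\epsilon^Cm(\Im z)$ if $1\leq\Im z\leq h-1$ and $\dist(\Re z,\bbZ)\geq\delta(\Im z)+\epsilon$;
\item if $A=1/(10x)$, then $v(z)=(\Im z-h+O(1))/x$ for $\Im z\geq h+1$.
\end{enumerate}
\end{prop}

\pf We work in the coordinate $\zeta=E(z)$. Put $r=e^{-2\pi h}$ and $\rho=Axr\leq r/10$. Let $\Omega$ be the unit disk with the two sets
$$
E\bigl(\{0\leq\Im z\leq h,\ |\Re z|\leq\delta(\Im z)\}\bigr),\qquad\{|\zeta|\leq r,\ \Re\zeta\geq\rho\}
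$$
removed. Let $\Omega^+=\Omega\cup\bbD_{r/2}$. Both domains are simply connected. Note that $h$ and $\log(1/\min\delta)$ are $O(J)$. The pieces of $\partial\Omega^+$ are Lipschitz arcs meeting at definite angles, and this has two consequences.

\smallskip

(a) The hyperbolic distance $d(\zeta)$ from $0$ to $\zeta$ in $\Omega^+$ is $O(J+\log(1/\dist(\zeta,\partial\Omega^+)))$. Indeed one can move away from the boundary, go to the negative real axis, and follow it to $0$.

\smallskip

(b) If a continuum in $\Omega^+$ is at distance at least $e^{-O(J)}$ from $\partial\Omega^+$, then its Green function with pole at infinity is at least $e^{-O(J)}$ outside $\Omega^+$. Indeed one can go from any point of $\bbD\setminus\Omega^+$ to the positive real axis, and then outward along it, by a Harnack chain of $O(J+\int dy/\delta)$ disks.

\smallskip

Let $\phi:\Omega\to\bbD$ be the Riemann map with $\phi(0)=0$ and $\phi'(0)>0$. By reflection in the line $\Re\zeta=\rho$, it extends to a univalent meromorphic function on $\Omega^+$ with a pole at $2\rho$. Put $t_0(z)=\log\phi(E(z))/(2\pi ix)$ and $v=\Im t_0$, extended by zero. Then
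$$
\frac1{t_0'(z)}=x\Bigl(1-\frac\zeta{2\rho}\Bigr)p_0(\zeta),
$$
where $p_0$ is holomorphic without zeros on $\Omega^+$, and $p_0(0)=p_0(2\rho)=1$. Let $\Psi$ be a M\"obius image of $\phi$ which is holomorphic on $\Omega^+$, and write $\Psi[\cdot,\cdot]$ for its divided difference. Then
$$
p_0(\zeta)=\frac{\Psi[\zeta,0]\,\Psi[\zeta,2\rho]}{\Psi'(\zeta)\,\Psi[0,2\rho]}.
$$
So Koebe's theorem gives $\bigl|\log|p_0(\zeta)|\bigr|\leq C(1+d(\zeta))$, uniformly in $\rho$.

The domain $\Omega$ is circularly symmetric about the negative real axis. So $m(y)=v(1/2+iy)$, and $m$ is increasing with $m'(y)=|t_0'(1/2+iy)|$. For $1/2\leq y\leq h+1$, the distance from $1/2+iy$ to the boundary of $E^{-1}(\Omega)$ is $\asymp1$. Koebe's theorem then gives $m'\asymp m$. The formula for $t_0'$ gives $m(h+1)\asymp\rho/(xr)=A$. This proves (2), and also $\tau\geq Ae^{-CJ}\geq A^{1/2}$. Statement (3) follows from a horizontal Harnack chain, and (4) from Koebe's theorem for $\phi$ on $\bbD_\rho$.

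Outside $\bbD_{r/4}$, Beurling's estimate gives $v\leq CA(\dist(\zeta,\partial\Omega)/r)^{1/2}$. So by (a), the set $\{v\geq\tau/2\}$ and the point $-1/2$ lie in a hyperbolic disk $\KK=\{d\leq O(J)\}$. By Koebe's theorem and (b), the Green function $g$ of $\hat\bbC\setminus\KK$ is at least $\gamma=e^{-CJ}$ outside $\Omega^+$. As $g$ is $1/2$-H\"older with an absolute constant, the set $\{g\leq\gamma/2\}$ is at distance at least $c\gamma^2$ from $\partial\Omega^+$. By (a), the holomorphic function
$$
k_0(\zeta)=\frac{p_0(\zeta)-1}{\zeta(\zeta-2\rho)}
$$
is bounded by $e^{CJ}$ on that set.

Truncate the Faber series of $k_0$ on $\KK$ at degree $N$. This gives a polynomial $k$, with real coefficients by symmetry. The usual proof of the Bernstein--Walsh theorem \cite{gaier}, with Cauchy integrals over $\{g=\gamma/2\}$ and $\{g=\gamma/4\}$, shows that
$$
|k-k_0|\leq e^{CJ-N\gamma/4}\ \text{ on }\KK,\qquad|k|\leq e^{CJ+CN}\ \text{ on }\bbD.
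$$
Take $N=\lceil e^{C'J}\rceil$, with $C'$ a large absolute constant, and put
$$
p(\zeta)=1+\zeta(\zeta-2\rho)k(\zeta),\qquad X(z)=x\Bigl(1-\frac\zeta{2\rho}\Bigr)p(\zeta).
$$
Then $X$ vanishes where $\zeta=2\rho$. If $C_*$ is large, $|X|\leq\sup_{\bbD}|p|/(Ar)\leq A^{-1/2}$.

The polynomial $p$ has no zeros on $\KK$. Let $t$ be the primitive of $1/X$ on $\{v>\tau/2\}$ with $t-t_0\to0$ at $+i\infty$. Then
$$
\frac{d(t-t_0)}{d\zeta}=\frac{Ar}{\pi i}\,\frac{k-k_0}{p\,p_0}.
$$
The right side is holomorphic on $\KK$. For $C'$ large, integrating it gives $|t-t_0|\leq\tau/100$. Since $t_0$ maps $\{v>\tau/2\}$ conformally onto $\bbH_{\tau/2}$, the function $t$ is univalent on $\{v>0.6\tau\}$, and the image of this set contains $\bbH_{0.7\tau}$. Put $\chi(w)=t^{-1}(w+t(1/2+i/2))$. This defines a model satisfying (1). As $X$ is real on the line $\Re z=1/2$, the curve $\chi(i\bbR_+)$ lies on that line. $\diamond$

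\subsection{Inverse renormalization}

Fix a small absolute constant $\varepsilon_0>0$. Let $\SSS_x$ be the compact class of maps $F(z)=z+x+\phi(z)$, where $\phi$ is holomorphic and $1$-periodic on $\bbH$ with $|\phi(z)|\leq\varepsilon_0e^{-2\pi\Im z}$. Such maps are univalent on $\bbH_1$. A set $\Lambda\subset\bbH_1$ is {\it invariant} if $T(\Lambda)=F(\Lambda)=\Lambda$. Its {\it height} is $\inf_\Lambda\Im z$. The following is a variant of Yoccoz's gluing construction.

\begin{prop}\label{glue}
Let $1/x=a+x'$, with $a\geq1$ an integer and $0<x'<1$. Let $\hat F\in\SSS_{x'}$, and let $(X,\chi)$ be a model for $x$. There are $F\in\SSS_x$ and a quasiconformal homeomorphism $\sigma$ of $\bbC$ commuting with $T$, such that
$$
|\sigma(z)-z|\leq C,\qquad\|\partial\sigma-1\|_{L^2(\bbC/\bbZ)}\leq C\sup|X|,
$$
and the following hold.
\begin{enumerate}
\item To each invariant set $\hat\Lambda\subset\bbH_C$ of $\hat F$ corresponds a $1/x$-periodic set $\Lambda^*$. It agrees with $\hat\Lambda$ on the strip $0\leq\Re w\leq1/x-1$, and the heights of the two sets differ by at most $1$. If $\chi(\Lambda^*)\subset\bbH_C$, then $\Lambda=\sigma\chi(\Lambda^*)$ is invariant for $F$.
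\item If $\hat\Lambda$ is a domain containing a half-plane, so is $\Lambda$. If $\hat\Lambda/\bbZ$ is finite, so is $\Lambda/\bbZ$. Its cardinality and the imaginary parts of its points are then bounded in terms of $x$ and of those of $\hat\Lambda/\bbZ$.
\item If $X(z)=0$ and $\Im z>C$, then $\sigma(z)$ is a fixed point of $F$.
\item For the trivial model there is a holomorphic map $\xi$ on the set $\{\Im w>C,\ |\Re w|<10\Im w\}$, with $|\xi(w)-xw|\leq C$, which sends points of $\hat\Lambda$ to points of $\Lambda$.
\end{enumerate}
\end{prop}

\pf Put $p=1/x$ and $G(w)=\hat F(w)+a=w+p+\phi(w)$. Fix a smooth function $\lambda:\bbR\to[0,1]$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
\begin{equation}\label{theta}
\Theta(w)=w+\lambda(\Re w-p+1)\,\phi(w-p),\qquad0\leq\Re w\leq p.
\end{equation}
Extend $\Theta$ by the rule $\Theta(w+p)=G(\Theta(w))$ to the convex set $\{\Im w>1,\ |\Re w|<20\Im w+2p\}$. This uses $O(\Im w)$ iterates of $G^{\pm1}$, so $\Theta$ is $C^1$-close to the identity, and hence injective.

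Both the Beltrami coefficient of $\Theta$ and the map $\tilde T=\Theta^{-1}T\Theta$ extend $p$-periodically, to $\bbH_1$ and $\bbH_2$ respectively. The coefficient is preserved by $\tilde T$, is $O(\varepsilon_0e^{-2\pi\Im w})$, and vanishes unless $\Re w\in[-1,0]+p\bbZ$. We have $\tilde T=T$ outside the set
$$
Z=\{\Im w\geq1,\ \Re w\in[-2,0]+p\bbZ\}.
$$

Push the coefficient forward by $\chi$ and extend it by zero. This gives a small $1$-periodic coefficient $\mu$ on $\bbC$, with $\int_{\bbC/\bbZ}|\mu|^q\leq C\sup|X|^2$ for $q=1,2,4$. Solve the Beltrami equation on $\bbC/\bbZ$ by the usual Neumann series \cite{aim}, with Cauchy kernel $\pi\cot\pi z$. The solution $\sigma$ has $\bar\partial\sigma$ bounded in $L^1\cap L^4$. It therefore satisfies the stated bounds, and $\sigma(z)-z$ has a limit at $+i\infty$.

The set $\chi(Z)$ is closed, and $\chi(Z\setminus\bbH_2)$ lies below height $5$. So we can define $\tilde F$ on $\bbH_6$ as $\chi\tilde T\chi^{-1}$ on $\chi(\bbH_2)$, and as the time-one map of $X$ outside $\chi(Z)$. The two definitions agree where both apply. The map $\tilde F$ commutes with $T$ and preserves $\mu$. Also $\tilde F-\id$ is bounded and tends to $x$ at $+i\infty$. So $F=\sigma\tilde F\sigma^{-1}$ is holomorphic on $\bbH_C$, and $F-\id$ is bounded and periodic with limit $x$. After composing $\sigma$ with a bounded vertical translation, $F\in\SSS_x$.

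Let $\Lambda^*$ be the $p$-periodic set which equals $\Theta^{-1}(\hat\Lambda)$ on $0\leq\Re w\leq p$. Since $\hat\Lambda$ is invariant under $G$ and $T$, the set $\Lambda^*$ is invariant under $\tilde T$. Moreover $\Theta$ extends equivariantly to a homeomorphism from $\Lambda^*$ onto $\hat\Lambda$. This gives (1) and (2). Zeros of $X$ lie outside $\chi(\bbH)$, which gives (3). For (4), take $\xi=\sigma\chi\Theta^{-1}$. $\diamond$

\medskip

Squares will have sides parallel to the axes. The {\it deficit} of a set $\Lambda$ in a square $\mathcal Q$ is $|\mathcal Q\setminus\Lambda|/|\mathcal Q|$.

\begin{lemma}\label{trivial}
Let $n\leq n'$ and $b=\beta_{n-1}/\beta_{n'-1}$. Start from $\hat F\in\SSS_{\alpha_{n'}}$ and an invariant set $\hat\Lambda\subset\bbH_{b(y+C)}$, with $y\geq C$. Applying Proposition \ref{glue} with the trivial models for $\alpha_{n'-1},\dots,\alpha_n$ gives $F\in\SSS_{\alpha_n}$ and an invariant set $\Lambda\subset\bbH_y$.

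Suppose moreover that $\hat\Lambda$ has deficit at most $d\leq1$ in every square of side $s'\geq1$ in the strip $by_1\leq\Im w\leq by_2$. If $Cs'\leq s\leq y_1$, then $\Lambda$ has deficit at most $d+Cs'/s$ in every square of side $s$ in the strip $y_1+Cs'\leq\Im z\leq y_2-Cs'$.
\end{lemma}

\pf Each step multiplies heights by $\alpha_j$, up to an error $O(1)$. These errors add up to $O(e_n)=O(1)$. For the same reason, the composition $\xi$ of the maps in Proposition \ref{glue}(4) satisfies $|\xi(w)-w/b|\leq C$ on $\{\Im w>Cb,\ |\Re w|<5\Im w\}$.

Let $\mathcal Q$ be a square of side $s$ as in the statement. By periodicity we may assume that its centre is within $1$ of the imaginary axis. Then $\mathcal Q\subset\xi(\mathcal Q')$, where $\mathcal Q'$ is a square of side at most $b(s+Cs')$, which lies in the first strip and is tiled by squares of side $s'$. On $\mathcal Q'$, Cauchy's estimate gives $|\xi'|\leq(1+C/s)/b$. Since $\mathcal Q\setminus\Lambda\subset\xi(\mathcal Q'\setminus\hat\Lambda)$, the lemma follows. $\diamond$

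\medskip

Say that $x$ has {\it property} (P) if there are univalent maps $f_N\to f$ on a Jordan domain $W\ni0$, all fixing $0$ with rotation number $x$, such that:
\begin{itemize}
\item $f$ has small cycles, that is, periodic orbits other than $0$ in every neighbourhood of $0$;
\item there are $f_N$-invariant domains $\Sigma_N\ni0$, lying in a fixed compact subset of $W$, with $\inf_N|\Sigma_N|>0$.
\end{itemize}
In that case $f$ is not linearizable. Any Hausdorff limit of the sets $\overline{\Sigma_N}$ is an $f$-invariant continuum, and has positive area by upper semicontinuity. Filling in its bounded complementary components gives a hedgehog of positive area.

Proposition \ref{glue} loses a fixed amount of height, so it cannot be applied to a hedgehog close to the boundary of the domain. The next lemma deals with this.

\begin{lemma}\label{modular}
If the irrational number $x'\in(0,1)$ has property (P), then so does $x=1/(a+x')$ for every integer $a\geq1$.
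\end{lemma}

\pf Pass to a subsequence along which $\overline{\Sigma_N}$ converges, and let $K$ be the resulting hedgehog. Apply Proposition \ref{domains} to $K$, with $B$ and $n$ large, and put $\beta=\beta_{n-1}$. Lift $f$ by $\varphi_n\circ E$ to a map $w+x'+\phi(w)$. By (\ref{L1}), on $\bbH_{C\beta}$ we have
$$
|\Im\phi|\leq C\beta,\qquad|\phi'(w)|\leq C\beta/\Im w,
$$
and hence $|\phi|\leq C\beta\log(1/\beta)$. The lift of $K$ lies in $\bbH_{B\beta}$. Fix a large absolute constant $B'$, and take $B$ much larger. For large $N$, the lift of $f_N$ satisfies the same bounds on $\bbH_{B'\beta}$, and the lift $\hat\Sigma_N$ of $\Sigma_N$ lies in $\bbH_{B\beta}$.

With $p=1/x$, formula (\ref{theta}) now defines maps $\Theta_N\to\Theta$ above height $B'\beta$. They are $C^1$-close to the identity and change heights by $O(\beta)$. Their Beltrami coefficients define converging complex structures on $\bbH_{B'\beta}/p\bbZ$, and we uniformize these by the punctured disk, with converging normalizations. The maps $\Theta_N^{-1}T\Theta_N$ are defined above height $(B'+C)\beta$. They become univalent maps with rotation number $x$, and converge to the map obtained in the same way from $f$.

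As in Proposition \ref{glue}, the domains $\hat\Sigma_N$ give invariant domains. These lie above height $(B-C)\beta$, hence in a fixed compact subset of the domain of the new maps. Their areas are bounded below, since the changes of coordinates are conformal and converge locally uniformly. The small cycles of $f$ give small cycles of the new limit map. $\diamond$

\section{Construction of examples}

Let $\alpha\notin\AAA$, and fix an orbit $(Y_n)$ with an infinite set $S$ of critical indices. We choose a model at each level $n$, and then renormalize backwards from a deep level.

\subsection{Choice of the models}

Put $\theta=1/(4C_*)$. Let $C_3$, and then $k_0$, be large absolute constants. To each level $n$ we attach an integer $k\geq k_0$, a set of indices $g\in[k_0,k]$ containing $k$, and a height $t_g\geq2$ for each index. The slits will have half-width at most $2^{-g}$ below height $t_g$. The {\it cost} of these data is $J_n=\sum_g2^gt_g$. We shall maintain the inequality
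\begin{equation}\label{cost}
J_n+4^ke_n\leq\theta Y_n/2.
\end{equation}
We start at a level $n_0\in S$, with $k=k_0$ and the single height $t_{k_0}=2\cdot16^{k_0}$. If $n_0$ is large, (\ref{cost}) holds.

If $\theta\ell_n<4^k$, the level $n$ is {\it inactive}. We use the trivial model. At level $n+1$ we keep $k$ and the indices, and replace each $t_g$ by $t_g/\alpha_n$.

Otherwise the level is {\it active}, and is of one of two types.
\begin{itemize}
\item[I.] If $J_n\leq\theta\ell_n$, put $h=\max t_g$, $J=J_n$ and $A=\exp(\exp(C_*J))$. Then $A\leq\alpha_n^{-1/2}$.
\item[II.] If $J_n>\theta\ell_n$, put $J=\theta\ell_n$ and $A=1/(10\alpha_n)$, and define $h$ by $\sum_g2^g\min(h,t_g)=J$.
\end{itemize}
In both cases $h\geq2$ and $J\geq2^k$. Put
$$
\delta(y)=\min_g\bigl(2^{-g}+(y-t_g)^+\bigr),\qquad0\leq y\leq h.
$$
Then $\int_0^hdy/\delta\leq\sum_g2^g\min(h,t_g+1)\leq2J$, and we use the model given by Proposition \ref{model}. At level $n+1$ we replace $k$ by $k+1$, keep only the indices with $t_g>h$, and add the index $k+1$. The new heights are
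$$
\hat t_g=(t_g-h+C_3)/\alpha_n,\qquad\hat t_{k+1}=C_3A.
$$

\begin{lemma}\label{choice}
Inequality (\ref{cost}) holds for all $n\geq n_0$, and every $n\geq n_0$ in $S$ is active of type I.
\end{lemma}

\pf Assume (\ref{cost}) at level $n$. If $n\in S$, then $J_n+4^k<\theta\ell_n$, so $n$ is active of type I.

If $n$ is inactive, it is therefore not critical, and
$$
\theta Y_{n+1}/2\geq(J_n+4^ke_n-4^k)/\alpha_n=J_{n+1}+4^ke_{n+1}.
$$
If $n$ is of type II, it is again not critical. We have $J_{n+1}\leq(J_n-\theta\ell_n+CC_32^k)/\alpha_n$, where $\theta\ell_n\geq4^k$ and $1/\alpha_n\geq4^{k+2}$. Hence
$$
J_{n+1}+4^{k+1}e_{n+1}\leq(J_n-\theta\ell_n/2)/\alpha_n\leq\theta Y_{n+1}/2.
$$
If $n$ is of type I, then $2C_*J\leq\min(Y_n,\ell_n)$. Since $J\geq2^k$,
$$
J_{n+1}+4^{k+1}e_{n+1}\leq2^{k+1}C_3A+4^{k+2}\leq\frac\theta2\exp(\exp(2C_*J))\leq\theta Y_{n+1}/2.\ \diamond
$$

\subsection{Hedgehogs of positive area}

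By Lemma \ref{choice} there are infinitely many active levels. Let $n_k$, for $k\geq k_0$, be the one which carries the integer $k$, so that $n_{k_0}=n_0$. Let $m_k$ be the function $m$ of its model. Define
$$
y_{k_0}=16^{k_0},\qquad y_{k+1}=\frac{\beta_{n_k}}{\beta_{n_{k+1}-1}}\bigl(m_k(y_k+C_3)+C_3\bigr).
$$
Fix $N>k_0$. At level $n_N$ take the translation by $\alpha_{n_N}$, with the invariant domain $\bbH_{y_N}$. Apply Proposition \ref{glue} at each level down to $n_0$, with the models chosen above. At level $n_k$ this gives a map $F_k\in\SSS_{\alpha_{n_k}}$ and a domain $\Sigma_k$.

\begin{lemma}\label{area}
For $k_0\leq k\leq N$, the domain $\Sigma_k$ is invariant and lies in $\bbH_{y_k}$. For each index $g$ of level $n_k$, its deficit is at most $10\cdot2^{-g}+2^{-k}$ in every square of side $16^k$ in the strip $y_k\leq\Im z\leq t_g$.
\end{lemma}

\pf This is clear for $k=N$. Assume it for $k+1$. We use the notation of Propositions \ref{model} and \ref{glue} at level $n_k$. Put $m_0=m_k(y_k+C_3)$ and $s=16^{3k}$. Since $J\geq2^k$, both $\tau$ and $A^{1/2}$ exceed $s^2$.

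By Lemma \ref{trivial}, the domain $\hat\Sigma$ at level $n_k+1$ lies in $\bbH_{m_0+1}$. For each index $g'$ of that level, its deficit is at most
\begin{equation}\label{deficit}
10\cdot2^{-g'}+2^{-k-1}+O(4^{-k})
\end{equation}
in every square of side $s$ in the strip $m_0+\tau\leq\Im w\leq\hat t_{g'}-\tau$. The corresponding periodic set $\Sigma^*$ lies in $\bbH_{m_0}$. By Proposition \ref{model}(1), $\chi(\Sigma^*)\subset\bbH_{y_k+C_3}$. So $\Sigma_k=\sigma\chi(\Sigma^*)$ is invariant and lies in $\bbH_{y_k}$.

Let $\mathcal Q$ be a square of side $16^k$ in the strip $y_k\leq\Im z\leq t_g$. Discard from $\mathcal Q$:
\begin{itemize}
\item the points within $4^k$ of the lines $\Im z=y_k$ and $\Im z=h$;
\item the points within $4^{-k}$ of the lines $\Re z\in1/2+\bbZ$;
\item the points with $\Im z\leq h$ and $\dist(\Re z,\bbZ)\leq2^{-g}+4^{-k}$.
\end{itemize}
This removes the proportion $2\cdot2^{-g}$ of the part of $\mathcal Q$ below height $h$, and at most a further area $O(4^{-k})|\mathcal Q|$. Let $z$ be a remaining point. We show that
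\begin{equation}\label{range}
m_0+9\tau\leq v(z)\leq\hat t_{g'}-2\tau,
\end{equation}
where $g'=k+1$ if $\Im z<h$, and $g'=g$ otherwise.

If $\Im z<h$, then $\delta(\Im z)\leq2^{-g}$. By Proposition \ref{model}(2) and (3),
$$
v(z)\geq c\,4^{-Ck}\exp\bigl(c(4^k-C_3)\bigr)\,m_0\geq10m_0\geq m_0+9\tau.
$$
Also $v(z)$ and $\tau$ are at most $CA$, so the upper bound holds because $C_3$ is large. If $\Im z>h$, the level is of type II and $t_g>h$. Then (\ref{range}) follows from Proposition \ref{model}(4), since $\Im z\geq\max(y_k,h)+4^k$ and $\tau\leq C/\alpha_{n_k}$.

Tile the strip $0\leq\Re w\leq1/\alpha_{n_k}-1$ as far as possible by squares of side $s$, and repeat the tiling with period $1/\alpha_{n_k}$. Since $|\chi'|\leq A^{-1/2}$, the gaps are mapped by $\chi$ to within $4^{-k}$ of the lines $\Re z\in1/2+\bbZ$. By (\ref{range}) and Proposition \ref{model}(1), each remaining point $z$ therefore lies in the image of a tile in which $\Sigma^*$ satisfies the bound (\ref{deficit}). This image has diameter less than $1$. By Koebe's theorem, the distortion of $\chi$ on the tile is $1+O(s/\tau)$.

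So the proportion of $\mathcal Q$ outside $\chi(\Sigma^*)$ is, up to an error $O(4^{-k})$, at most the larger of
$$
2\cdot2^{-g}+10\cdot2^{-k-1}+2^{-k-1}\qquad\text{and}\qquad10\cdot2^{-g}+2^{-k-1}.
$$
As $g\leq k$, the second is larger.

Finally, $\sigma^{-1}(\mathcal Q)$ lies in the $C$-neighbourhood of $\mathcal Q$. For any measurable subset $W$ of this neighbourhood,
$$
|\sigma(W)|^{1/2}\leq\|\partial\sigma\|_{L^2(W)}\leq|W|^{1/2}+C4^kA^{-1/2}.
$$
So the deficit of $\Sigma_k$ in $\mathcal Q$ is at most $10\cdot2^{-g}+2^{-k-1}+O(4^{-k})$. As $k_0$ is large, the lemma follows. $\diamond$

\medskip

\noindent{\bf Proof of Theorem \ref{main}:} If $\alpha\in\AAA$, apply Theorem \ref{zero}. Suppose $\alpha\notin\AAA$. Let $f_N$ be the projection by $E$ of the map $F_{k_0}$ constructed from level $n_N$. These maps are univalent on $\bbD_{e^{-2\pi}}$ and have rotation number $\alpha_{n_0}$. Along a subsequence they converge to a map $f$. By Lemma \ref{area}, the $f_N$-invariant domain $E(\Sigma_{k_0})\cup\{0\}$ lies in a fixed smaller disk. Its area is bounded below, because $\Sigma_{k_0}$ fills at least half of the strip $y_{k_0}\leq\Im z\leq2y_{k_0}$.

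It remains to find small cycles. Let $n\in S$ with $n_0\leq n<n_N$. By Lemma \ref{choice} this level is of type I, so $A\leq\alpha_n^{-1/2}$. By Propositions \ref{model} and \ref{glue}(3), the map at level $n$ has a fixed point of height at least $\frac1{4\pi}\log(1/\alpha_n)-C$. Its integer translates form an invariant set. Passing from level $j+1$ to level $j$ turns an invariant set of height $y$ into one of height at least $\alpha_jy-C$. So at every level down to $n_0$ we obtain an invariant set, finite modulo $\bbZ$, of height at least
$$
\frac1{4\pi}\beta_{n-1}\log(1/\alpha_n)-C,
$$
provided this number is large. By Lemma \ref{arith}(3), it takes arbitrarily large values on $S$. For fixed $n$, Proposition \ref{glue}(2) bounds the number of points and their imaginary parts independently of $N$. The resulting cycles of $f_N$ therefore converge, along a subsequence, to cycles of $f$ different from $0$. Hence $f$ has small cycles.

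Thus $\alpha_{n_0}$ has property (P). By Lemma \ref{modular}, applied $n_0$ times, so does $\alpha_0$. This gives a non-linearizable germ with rotation number $\alpha$ and a hedgehog of positive area. $\diamond$

\begin{thebibliography}{PM18b}

\bibitem[AIM09]{aim} K. Astala, T. Iwaniec and G. Martin, {\it Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem[Bis16]{biswas} K. Biswas, Positive area and inaccessible fixed points for hedgehogs, {\it Ergodic Theory Dynam. Systems} 36 (2016); arXiv:1010.4496.

\bibitem[Brj71]{brjuno} A. D. Brjuno, Analytic form of differential equations, {\it Trans. Moscow Math. Soc.} 25 (1971).

\bibitem[Che13]{cheraghi1} D. Cheraghi, Typical orbits of quadratic polynomials with a neutral fixed point: Brjuno type, {\it Comm. Math. Phys.} 322 (2013).

\bibitem[Che19]{cheraghi2} D. Cheraghi, Typical orbits of quadratic polynomials with a neutral fixed point: non-Brjuno type, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).

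\bibitem[Ch\'e11]{cheritat} A. Ch\'eritat, Relatively compact Siegel disks with non-locally connected boundaries, {\it Math. Ann.} 349 (2011); arXiv:0906.1048.

\bibitem[Gai87]{gaier} D. Gaier, {\it Lectures on complex approximation}, Birkh\"auser, 1987.

\bibitem[GM05]{gm} J. Garnett and D. Marshall, {\it Harmonic measure}, Cambridge University Press, 2005.

\bibitem[Lim26]{lim} W. R. Lim, Lebesgue measure of the postcritical set of neutral quadratic polynomials, arXiv:2609.35563.

\bibitem[NPS05]{nps} F. Nazarov, L. Polterovich and M. Sodin, Sign and area in nodal geometry of Laplace eigenfunctions, {\it Amer. J. Math.} 127 (2005).

\bibitem[PM93]{pmens} R. P\'erez-Marco, Sur les dynamiques holomorphes non lin\'earisables et une conjecture de V. I. Arnold, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 26 (1993).

\bibitem[PM97]{pmcircle} R. P\'erez-Marco, Fixed points and circle maps, {\it Acta Math.} 179 (1997).

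\bibitem[PM18a]{pmquasi} R. P\'erez-Marco, On quasi-invariant curves, arXiv:1802.06726.

\bibitem[PM18b]{pmbb} R. P\'erez-Marco, Solution to Briot and Bouquet problem on singularities of differential equations, arXiv:1802.03630.

\bibitem[Yoc95]{yoccoz} J.-C. Yoccoz, Th\'eor\`eme de Siegel, nombres de Bruno et polyn\^omes quadratiques, {\it Ast\'erisque} 231 (1995).

\bibitem[Yoc02]{yoccozcircle} J.-C. Yoccoz, Analytic linearization of circle diffeomorphisms, in {\it Dynamical systems and small divisors}, Lecture Notes in Math. 1784, Springer, 2002.

\end{thebibliography}

\end{document}
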